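\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\renewcommand{\labelenumi}{(\roman{enumi})}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\ii}{\mathrm i}
\newcommand{\dd}{\mathrm d}
\newcommand{\f}{\mathbf}
\newcommand{\ul}{\underline}
\newcommand{\cS}{\mathcal S}
\newcommand{\Sd}{\mathcal S_{\mathrm d}}
\newcommand{\cT}{\mathcal T}
\newcommand{\cE}{\mathcal E}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\diag}{diag}

\title{Local laws for mean-field random matrices\\ without stability assumptions}
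\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider $N\times N$ Hermitian random matrices with independent entries, arbitrary expectation, and variances of order at most $1/N$. We prove the optimal averaged and isotropic local laws on any spectral domain where the solution of the self-consistent equation is bounded. No lower bound on the variances and no stability of the equation is assumed. For a class of variance profiles that includes all block profiles, we prove the averaged law at every energy without even the boundedness assumption.
\end{abstract}

\section{Introduction}

\subsection{Overview}
Let $W=H+A$ be an $N\times N$ Hermitian random matrix with expectation $A$. Its spectrum on the scale $\eta$ around an energy $E$ is described by the Green function $G(z)=(W-z)^{-1}$ at $z=E+\ii\eta$. A \emph{local law} states that for $\eta\gg N^{-1}$ the matrix $G$ is close to the solution $M$ of the self-consistent equation
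\begin{equation}\label{MDE}
\Pi(M):=I+zM+\cS(M)M-AM=0,\qquad \cS(X):=\E[HXH].
\end{equation}

He, Knowles, and Rosenthal \cite{HKR} studied the general mean-field model, in which the entries are independent with variances $O(N^{-1})$ and $A$ is arbitrary. Their main theorem gives optimal bounds on $\Pi(G)$, assuming $\|M\|=O(1)$ and an a priori bound on $G-M$. To pass from $\Pi(G)\approx0$ to $G\approx M$ they needed stability of \eqref{MDE}. They carried out this passage for Wigner matrices $H$ and bounded $A$, with stability as a hypothesis, and left the general case open.

Later work has relied on nondegeneracy of $\cS$. Following the analysis of primitive variance profiles in \cite{AEK}, optimal local laws were proved in the bulk \cite{EKS}, at the edges \cite{AEKS}, and throughout the spectrum \cite{EHR}. The last result assumes that $A$ and $M$ are bounded and, for independent entries, that all variances are at least $c/N$. Recently Cipolloni, Erd\H{o}s, and Henheik \cite{CEH} removed the boundedness of $M$, and allowed any polynomially bounded $A$, when $H$ is a Wigner matrix and $\eta\im\tr M\geq N^\varepsilon$. Particular degenerate profiles, such as the Hermitization in \cite{AEKc}, have been treated using their special structure. For general profiles, the results known to us hold away from the spectrum or on scales much larger than $N^{-1}$; see \cite{AEKN} and \cite[Theorem 2.1]{EKS}.

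In this paper we prove the following.
\begin{enumerate}
\item For the entire class of matrices of \cite{HKR}, the condition $\|M\|=O(1)$ alone implies the optimal local law (Theorem \ref{thm:main}). The variances may vanish in any pattern.
\item For profiles of bounded complexity, including all profiles with variances comparable to $1/N$ and all block profiles, the averaged law holds with no condition on $A$, $M$, or the density of states (Theorem \ref{thm:block}).
\end{enumerate}
We treat independent entries only. We also do not pursue the finer dependence on the observable, or the improvements outside the spectrum, that are found in \cite{CEH,EHR} under their hypotheses.

Our proof never inverts the linearization of \eqref{MDE}. We build the matrix by a jump process and move a matrix-valued spectral parameter along a random characteristic, on which the Green function is almost a martingale. The characteristic misses its target slightly, and a small imaginary regularization absorbs the discrepancy. Characteristics go back to Pastur \cite{Pas} and were used for local laws in \cite{HL,vSW}; we take the random version from von Soosten and Warzel \cite{vSW}. Matrix-valued characteristics combined with a comparison argument appear in \cite{EHR}, and a jump process replaces Brownian motion in \cite{HK}. Our process is compound Poisson. It matches three moments of $H$, and we return to $H$ by moment matching \cite{TV}, in the self-consistent form of \cite{KY}.

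Three further ingredients let us dispense with nondegeneracy.
\begin{enumerate}
\item The regularization is a matrix $\ii D$, chosen by a fixed point argument so that $\tr(D\im M)$ is of order $N^\varepsilon$. Removing it then costs only $N^\varepsilon/\eta$ in trace norm, up to a logarithm, although $\|D\|$ may be much larger than $\eta$.
\item We split the entries of $H$, in a way that depends on $\im M$, into a well-connected part and a part with small total variance. The flow is used only for the first part.
\item The second part need not be small in norm. An approximate factorization shows that it can nevertheless be treated perturbatively.
\end{enumerate}

\subsubsection*{Conventions}
Only quantities called fixed or constant are independent of $N$, and $N$ is always large. We write $a\lesssim b$ for $a=O(b)$. The operator, Hilbert--Schmidt, and trace norms are $\|\cdot\|$, $\|\cdot\|_2$, and $\|\cdot\|_1$. We set $\ul B=N^{-1}\tr B$ and $\im B=(B-B^*)/2\ii$.

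\subsection{Basic definitions}
Throughout, $A=A^*$ is an arbitrary deterministic matrix, and $H=H^*$ is real or complex.

\begin{assumption}\label{ass}
The entries $(H_{ij})_{i\leq j}$ are independent and centred, and $\E|\sqrt NH_{ij}|^p\leq C_p$ for every fixed $p$.
\end{assumption}

The variance profile is $S=(s_{ij})$, where $s_{ij}=\E|H_{ij}|^2$. For $\eta>0$, equation \eqref{MDE} has a unique solution $M=M(z)$ with $\im M>0$ \cite{HFS}.

An event has \emph{high probability} if its complement has probability $O(N^{-C})$ for every fixed $C$. We write $X\prec Y$, or $X=O_\prec(Y)$, if $|X|\leq N^\varepsilon Y$ with high probability for every fixed $\varepsilon>0$, uniformly in all parameters that are not fixed. For a matrix $X$, the notation $X=O_\prec(Y)$ means $\langle\f x,X\f y\rangle\prec Y$ for deterministic unit vectors $\f x,\f y$. For polynomially bounded variables we pass freely between such bounds and bounds on all moments.

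\subsection{The local law for mean-field matrices}

\begin{theorem}[Local law]\label{thm:main}
Suppose that Assumption \ref{ass} holds. Fix $\tau\in(0,1)$, and let $z=E+\ii\eta$ with $E\in\mathbb R$ and $N^{-1+\tau}\leq\eta\leq\tau^{-1}$.
\begin{enumerate}
\item If $\|M(z)\|=O(1)$, then for every deterministic matrix $B$ we have at $z$
\[
\ul{B(G-M)}=O_\prec\Big(\frac{\|B\|}{N\eta}\Big).
\]
\item If $\|M(E+\ii\eta')\|=O(1)$ uniformly for $\eta'\geq\eta$, then we have at $z$
\[
G-M=O_\prec(\Psi),\qquad \Psi:=\sqrt{\frac{\|\im M\|+\eta}{N\eta}}+\frac1{N\eta}.
\]
\end{enumerate}
\end{theorem}

\begin{remark}
These are the error bounds that are optimal for Wigner matrices in the bulk. The hypothesis of (ii) is the boundedness of $M$ on a spectral domain, as in \cite[Theorem 1.9]{HKR}. The other three hypotheses of that theorem (constant variances, bounded $A$, and stability) are removed. Part (ii) also shows that on such a domain the a priori bound assumed in \cite[Theorem 1.5]{HKR} always holds, with control parameter $\Psi$.
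\end{remark}

\subsection{Application to block profiles}
To remove the remaining hypothesis, define
\[
\kappa_S:=\max\bigg\{1,\ \sup_{v\in(0,\infty)^N}\sum_i\max_j\frac{s_{ji}v_i}{(Sv)_j}\bigg\},\qquad 0/0:=0.
\]
The supremum is at most $N$, is subadditive in the nonnegative matrix $S$, and is at most $1$ if $S$ has rank one. Hence $\kappa_S=O(1)$ whenever $S$ is entrywise comparable to a sum of $O(1)$ nonnegative matrices of rank one. This includes every profile that is comparable to a constant on each of $O(1)$ rectangular blocks. The block sizes and the constants are arbitrary, and zero blocks are allowed.

\begin{theorem}\label{thm:block}
Suppose that Assumption \ref{ass} holds and that $\E|H_{ij}|^p\leq C_ps_{ij}^{p/2}$ for every fixed $p$. Fix $C>0$. Then, uniformly in $A$, $E\in\mathbb R$, $\eta\in[N^{-C},N^C]$, and deterministic $B$,
\[
\ul{B(G-M)}=O_\prec\Big(\frac{\kappa_S^2\|B\|}{N\eta}\Big).
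\]
\end{theorem}

\begin{corollary}\label{cor}
Let $n(x)$ be the number of eigenvalues of $W$ in $(-\infty,x]$, and let $\varrho$ be the probability measure with Stieltjes transform $\ul M$. Under the assumptions of Theorem \ref{thm:block}, uniformly in $x\in\mathbb R$,
\[
N\varrho\big((-\infty,x-N^{-C}]\big)-O_\prec(\kappa_S^2)\leq n(x)\leq N\varrho\big((-\infty,x+N^{-C}]\big)+O_\prec(\kappa_S^2).
\]
\end{corollary}

\begin{remark}
Some condition on $M$ or on $S$ is necessary. Take $A=0$, let $H$ be diagonal with entries $\pm N^{-1/2}$, and let $z=\ii N^{-1/2}$. Then $\im\ul G=\sqrt N/2$, whereas $\im\ul M=\sqrt N(\sqrt5-1)/2$. So Theorem \ref{thm:main} is false without a bound on $M$. Here $\kappa_S=N$, so the exponent of $\kappa_S$ in Theorem \ref{thm:block} cannot be less than $1$. We do not know whether $1$ is attainable.
\end{remark}

\section{Preliminaries}

\paragraph{Additional notation.}
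By independence, $\cS=\Sd+\cT$, where
\[
\Sd(X)_{ij}=\delta_{ij}\sum_ks_{ik}X_{kk},\qquad \cT(X)_{ij}=(1-\delta_{ij})\E[H_{ij}^2]X_{ji}.
\]
Under Assumption \ref{ass},
\begin{equation}\label{Sbounds}
\|\Sd(X)\|\lesssim N^{-1}\|X\|_1,\qquad \|\cT(X)\|_2\lesssim N^{-1}\|X\|_2\leq N^{-1}\|X\|_1.
\end{equation}
For a matrix $Z$ with $\im Z>0$ we set $\|B\|_Z:=\|(\im Z)^{-1/2}B(\im Z)^{-1/2}\|$. This norm decreases when $\im Z$ increases.

\paragraph{Ward identity.}
If $X$ is Hermitian and $G=(X-Z)^{-1}$, then
\begin{equation}\label{ward}
\im G=G(\im Z)G^*=G^*(\im Z)G,\qquad \|(\im Z)^{1/2}G(\im Z)^{1/2}\|\leq1.
\end{equation}
By the Cauchy--Schwarz inequality, for $D\geq0$ and any $B,U$,
\begin{equation}\label{ward2}
|\tr BGD^{1/2}UD^{1/2}G|\leq\|B\|_Z\|U\|\tr(D\im G).
\end{equation}

\paragraph{Matrix-valued spectral parameters.}
Let $\mathcal V$ be the covariance operator of $H$ on the real Hilbert space of Hermitian matrices. Let $(A_k)$ be the image of a fixed orthonormal basis under $\mathcal V^{1/2}$, so that $\cS(X)=\sum_kA_kXA_k$. Let $(x_k)$ be a free standard semicircular family with respect to a tracial state $\varphi$. For $\im Z>0$ set $G(Z)=(W-Z)^{-1}$ and
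\begin{equation}\label{free}
M(Z):=(\mathrm{id}\otimes\varphi)\Big[\Big(\sum_kA_k\otimes x_k+(A-Z)\otimes1\Big)^{-1}\Big].
\end{equation}
It is known that $M(Z)^{-1}=A-Z-\cS(M(Z))$; see \cite{HT,HFS}. In particular, \eqref{free} extends $M(z)$. The bounds \eqref{ward} and \eqref{ward2} hold for the resolvent in \eqref{free}, with the trace $\tr\otimes\varphi$.

\begin{lemma}[Removing a regularization]\label{lem:remove}
Let $F$ be $G(\cdot)$ or $M(\cdot)$. Let $D>0$ and $\Delta=\ii D+D^{1/2}UD^{1/2}$ with $\|U\|\leq1/2$. Then
\[
\|F(z+\Delta)-F(z)\|_1\lesssim\frac{\log(2+\|D\|/\eta)}{\eta}\tr\big(D\im F(z+\Delta)\big).
\]
\end{lemma}

\begin{proof}
Put $\mu(Z)=\tr(D\im F(Z))$. Along a path with $\dot Z=D^{1/2}U'D^{1/2}$, the bound \eqref{ward2} gives
\begin{equation}\label{path}
|\tr B\dot F|\leq\|B\|_Z\|U'\|\mu,\qquad|\dot\mu|\leq\|D\|_Z\|U'\|\mu.
\end{equation}
On the segment from $z+\Delta$ to $z+\ii D$ we have $\im Z\geq\eta+D/2$, so $\mu\leq e\,\mu(z+\Delta)$ there. On the segment $z+\ii\lambda D$, $0\leq\lambda\leq1$, we have $\|D\|_Z=(\lambda+a)^{-1}$ with $a=\eta/\|D\|$. Hence
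\[
\mu(z+\ii\lambda D)\leq\frac{1+a}{\lambda+a}\,\mu(z+\ii D).
\]
Now integrate the first bound of \eqref{path} over both segments, using $\|B\|_Z\leq\|B\|/\eta$, and take the supremum over $\|B\|\leq1$.
\end{proof}

\paragraph{Concentration inequalities.}
We use the following standard results, in which $a>0$ is deterministic.
\begin{enumerate}
\item[(C1)] A martingale $(m_t)$ with $m_0=0$, jumps at most $a$, and predictable quadratic variation at most $a^2$ satisfies $\sup_t|m_t|\prec a$ (Freedman's inequality; see \cite{vdG}).
\item[(C2)] If $X_k$ are independent centred $N\times N$ matrices with $\|X_k\|\leq a$, and both $\sum_k\E X_kX_k^*$ and $\sum_k\E X_k^*X_k$ have norm at most $a^2$, then $\|\sum_kX_k\|\prec a$ \cite{Tro}.
\item[(C3)] If $\xi\in\mathbb C^N$ has independent centred entries bounded by $a$, and $B$ is deterministic, then $\langle\xi,B\xi\rangle-\E\langle\xi,B\xi\rangle\prec a^2\|B\|_2$ \cite{BK}.
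\item[(C4)] If $f$ is a function of independent variables, and $f^{(k)}$ is obtained by resampling the $k$th one, then $\E|f-\E f|^{2p}\leq C_p\E(\sum_k|f-f^{(k)}|^2)^p$ for $p\geq1$ \cite{BBLM}.
\end{enumerate}

\paragraph{Truncation.}
In the proofs of the averaged laws we may assume that
\begin{equation}\label{trunc}
|H_{ij}|^2\leq\omega/N\quad\text{(Theorem \ref{thm:main})},\qquad |H_{ij}|^2\leq\omega s_{ij}\quad\text{(Theorem \ref{thm:block})},
\end{equation}
for a deterministic $\omega$ with $1\leq\omega\prec1$. To see this, truncate the normalized entries at $N^{\varepsilon_N}$, where $\varepsilon_N\to0$ sufficiently slowly, and recentre them. For every fixed $C$, this changes $H$ by $O(N^{-C})$ with high probability. It changes $\mathcal V$, and hence $\mathcal V^{1/2}$, by $O(N^{-C})$ as well. By \eqref{free} and the resolvent identity, the same is true of $G$ and $M$. In the setting of Theorem \ref{thm:block}, each $s_{ij}$ changes by a factor $1+o(1)$, and so does $\kappa_S$.

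\section{Proof of Theorem \ref{thm:main}}

\subsection{Two probabilistic estimates}
The first estimate treats the well-connected part of $H$. It does not require Assumption \ref{ass}.

\begin{proposition}\label{prop:flow}
Fix $c,C>0$. Let $H=H^*$ have independent centred upper-triangular entries with $|H_{ij}|^2\leq b_{ij}$, where $b_{ij}=b_{ji}$ is deterministic. Let $Z,R$ be deterministic matrices with
\[
-R^{-1}=Z+\Sd(R),\qquad\im R>0,
\]
and set $v_i=\im R_{ii}$. Suppose that $d,\theta\in(0,\infty)^N$, $\kappa\geq1$, and $q:=d+Sv$ satisfy
\begin{equation}\label{hyp}
\im Z\geq\diag(d),\quad d_i\geq N^c\kappa\theta_i,\quad d_i\geq N^{-C}q_i,\quad b_{ij}\leq\theta_iq_j,\quad\sum_i\theta_iv_i\leq\kappa
\end{equation}
for all $i,j$. Then, for deterministic $B$,
\[
\tr B\big((H-Z)^{-1}-R\big)\prec\kappa^2\|B\|_Z.
\]
\end{proposition}

The second estimate treats the remaining entries.

\begin{proposition}\label{prop:sparse}
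Fix $c\in(0,1)$. Let $H$ satisfy Assumption \ref{ass}, $|H_{ij}|^2\leq\omega/N$, and $\sum_{i,j}s_{ij}\leq N^{1-c}$. Let $R$ be deterministic and invertible with $\|R\|=O(1)$, and suppose that $F:=R^{-1}+\Sd(R)$ satisfies $\im F\leq-N^{-1}$. Then, for deterministic $B$,
\[
\tr B\big((H+F)^{-1}-R\big)\prec\|B\|.
\]
\end{proposition}

We first deduce Theorem \ref{thm:main} (i). The propositions are proved in Sections \ref{sec:flow} and \ref{sec:sparse}.

\subsection{Proof of the averaged law}
Fix $\delta\in(0,\tau/10)$ and set $\kappa=N^{2\delta}$ and $L=N^{3\delta}$.

\paragraph{Choice of the regularization.}
For a matrix $D\geq0$ define
\begin{equation}\label{defPhi}
R=M(z+\ii D),\quad v_i=\im R_{ii},\quad J=\cT(R),\quad\Phi(D)=L\Theta+J\Theta^{-1}J^*,
\end{equation}
where $\Theta=\diag(\theta)$ and
\[
\theta_i:=\frac{\kappa}{N(v_i+\eta)}.
\]
Note that $\sum_i\theta_iv_i\leq\kappa$ and $L\|\Theta\|\leq N^{-5\delta}$.

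\begin{lemma}\label{lem:fix}
There is a deterministic $D$ with $D=\Phi(D)$, $\|D\|\leq N^{-\delta}$, $\tr(D\im R)\leq2L\kappa$, and $\|R\|=O(1)$.
\end{lemma}

\begin{proof}
The continuous map
\[
D\longmapsto\frac{\Phi(D)}{\max\{1,\ N^\delta\|\Phi(D)\|,\ \tr(\Phi(D)\im R)/(2L\kappa)\}}
\]
sends the compact convex set $\{0\leq D\leq N^{-\delta}\}$ to itself. By Brouwer's theorem it has a fixed point $D$, and this satisfies $D>0$ and $\tr(D\im R)\leq2L\kappa$. Lemma \ref{lem:remove} gives
\begin{equation}\label{RM}
\|R-M\|_1\prec L\kappa/\eta.
\end{equation}
By \eqref{Sbounds}, the matrix $M^{-1}-R^{-1}=\ii D+\cS(R-M)$ has norm $o(1)$. Since $\|M\|=O(1)$, we obtain $\|R\|=O(1)$.

It follows that $\theta_i\gtrsim\kappa/N$ and $\|J\|_2^2\lesssim N^{-1}$, so that $\tr J\Theta^{-1}J^*\lesssim\kappa^{-1}$. Thus $\|\Phi(D)\|\lesssim N^{-2\delta}$ and $\tr(\Phi(D)\im R)\leq L\kappa+O(1)$. The denominator above therefore equals $1$.
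\end{proof}

We keep this $D$ from now on. Writing $J=(J\Theta^{-1/2})\Theta^{1/2}$ and using $D=\Phi(D)$, we find
\begin{equation}\label{Jsmall}
\|D^{-1/2}JD^{-1/2}\|\leq L^{-1/2}.
\end{equation}

\paragraph{Splitting the entries.}
Partition the indices into the $O(\log N)$ classes
\[
V_0=\{i:v_i\leq\eta\},\qquad V_l=\{i:2^{l-1}\eta<v_i\leq2^l\eta\}\quad(l\geq1).
\]
Start from the set of all pairs of indices and repeat the following step for as long as possible. If, for some $j$ and $l$, the remaining pairs $(j,k)$ with $k\in V_l$ form a nonempty set of total variance less than $N^{-\delta}$, delete these pairs and their transposes. Each $(j,l)$ is used at most once. The final symmetric set $\mathcal C$ therefore satisfies
\begin{equation}\label{deleted}
\sum_{(i,j)\notin\mathcal C}s_{ij}\lesssim N^{1-\delta}\log N.
\end{equation}

Write $H=H'+H''$, where $H''$ consists of the entries in $\mathcal C$. We mark the associated profiles and maps with the same primes. If $(i,j)\in\mathcal C$ and $i\in V_l$ with $l\geq1$, then the class $V_l$ contributes at least $N^{-\delta}v_i/2$ to $(S''v)_j$. If $i\in V_0$, then $\eta\geq v_i$. In both cases,
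\begin{equation}\label{core}
\theta_i\big(\eta+(S''v)_j\big)\geq\tfrac12N^{-\delta}\theta_i(v_i+\eta)\geq\omega/N\qquad\text{for }(i,j)\in\mathcal C.
\end{equation}

\paragraph{Adding $H'$.}
Let
\[
F=R^{-1}+\Sd'(R)=A-z-\ii D-J-\Sd''(R),\qquad R'=(H'+F)^{-1}.
\]
By \eqref{Jsmall} we have $\im F\leq-\eta$. Hence \eqref{deleted} and Proposition \ref{prop:sparse} give
\begin{equation}\label{RR}
\tr B(R'-R)\prec\|B\|
\end{equation}
for all deterministic $B$. In particular, the diagonal matrix $\cE:=\Sd''(R-R')$ satisfies $\|\cE\|\prec N^{-1}$. Set $v_i'=\im R'_{ii}$. With high probability,
\begin{equation}\label{event}
\|\cE\|\leq\tfrac14L\min_i\theta_i,\qquad\sum_i\theta_iv_i'\leq2\kappa,\qquad\tr(D\im R')\leq3L\kappa.
\end{equation}

\paragraph{Adding $H''$.}
Condition on a realization of $H'$ for which \eqref{event} holds. Put
\[
\Delta=\ii D+J+\cE,\qquad Z=z+\Delta-A-H'.
\]
Then $-(R')^{-1}=Z+\Sd''(R')$ and $(H''-Z)^{-1}=G(z+\Delta)$. By \eqref{Jsmall} and \eqref{event}, $\Delta$ has the form required in Lemma \ref{lem:remove}. In particular, $\im Z\geq\eta+D/2$.

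Take $d_i=\eta+L\theta_i/2$. The first bound in \eqref{event} gives $d+S''v'\geq\eta+S''v$. Using also \eqref{core} and $v_i'\leq\eta^{-1}$, we see that \eqref{hyp} holds for $H''$ and $R'$, with $2\kappa$ in place of $\kappa$, $c=\delta/2$, and $b_{ij}=\omega N^{-1}\f 1((i,j)\in\mathcal C)$. Proposition \ref{prop:flow} yields
\begin{equation}\label{GR}
\tr B\big(G(z+\Delta)-R'\big)\prec\kappa^2\|B\|_Z\leq\kappa^2\|B\|/\eta.
\end{equation}
Since $\|D\|_Z\leq2$, the choice $B=D$ gives $\tr(D\im G(z+\Delta))\prec L\kappa$. By Lemma \ref{lem:remove},
\[
\|G(z)-G(z+\Delta)\|_1\prec L\kappa/\eta.
\]
Together with \eqref{RM}, \eqref{RR}, and \eqref{GR}, this shows that $\tr B(G-M)\prec N^{5\delta}\|B\|/\eta$. As $\delta$ can be arbitrarily small, Theorem \ref{thm:main} (i) follows.\qed

\subsection{Proof of Proposition \ref{prop:flow}}\label{sec:flow}

\paragraph{Normalization.}
In this subsection $L:=N^c\kappa$ and $\Theta:=\diag(\theta)$. Multiply $H$, $Z$, and $B$ on both sides by $\diag(q)^{-1/2}$, and $R$ on both sides by $\diag(q)^{1/2}$. Replace $d_i$, $\theta_i$, $v_i$, $b_{ij}$ by $d_i/q_i$, $\theta_i/q_i$, $q_iv_i$, $b_{ij}/(q_iq_j)$. The hypotheses and the conclusion are unchanged, so we may assume that $q_i=1$ for all $i$. Then
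\begin{equation}\label{norm}
s_{ij}\leq b_{ij}\leq\min(\theta_i,\theta_j)\leq L^{-1},\qquad\sum_js_{ij}v_j\leq1,\qquad\sum_js_{ij}b_{ij}v_j\leq\theta_i.
\end{equation}
Since $\im(-R^{-1})\geq I$, the Ward identity gives $v_i\leq1$ and $|R_{ij}|^2\leq\min(v_i,v_j)$.

For a matrix $G$ put
\[
w_{\alpha\beta}:=\frac{(G-R)_{\alpha\beta}}{\sqrt{v_\alpha v_\beta}},\qquad g_{ij}:=|G_{ij}|+|G_{ji}|.
\]
We call $G$ \emph{regular} if $\max_{\alpha,\beta}|w_{\alpha\beta}|\leq3$. A regular matrix satisfies
\begin{equation}\label{reg}
|G_{ij}|\leq4\sqrt{\min(v_i,v_j)},\qquad\im G_{ii}\leq4v_i.
\end{equation}
A \emph{perturbation at $ij$} is a matrix $X=h\f e_i\f e_j^*+\bar h\f e_j\f e_i^*$. We allow $i=j$, and in that case we still treat $i$ and $j$ as distinct labels when counting indices. If $G$ is regular and $\|X\|=o(1)$, then the series
\begin{equation}\label{series}
(G^{-1}+X)^{-1}=\sum_{k\geq0}(-GX)^kG
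\end{equation}
converges, because only a bounded $2\times2$ block of $G$ is iterated. By \eqref{reg}, the perturbation changes each $w_{\alpha\beta}$ by $O(\|X\|)$.

For each $i\leq j$ take an independent Poisson clock of rate one. Start from $H_0=0$, and whenever this clock rings add a fresh copy of $H_{ij}$ to the entry $(i,j)$, keeping the matrix Hermitian. This defines a process $(H_t)$. We first prove the desired estimate for $H_1$.

\begin{lemma}\label{lem:poisson}
The matrix $\widetilde G=(H_1-Z)^{-1}$ satisfies $w_{\alpha\beta}\prec N^{-c/2}$ and $\tr B(\widetilde G-R)\prec\kappa^2\|B\|_Z$.
\end{lemma}

\begin{proof}
\emph{The characteristic.} Define
\[
G_t=(H_t-Z_t)^{-1},\qquad\dot Z_t=-\Sd(G_t),\qquad Z_0=Z+\Sd(R).
\]
Then $G_0=R$ and
\[
Z_t=Z+(1-t)\Sd(R)-Y_t,\qquad Y_t:=\int_0^t\Sd(G_r-R)\,\dd r.
\]
Let $T$ be the first time at which $|w_{\alpha\beta}|\geq1$ for some $\alpha,\beta$, or $|(Y_t)_{ii}|\geq d_i/2$ for some $i$, or $t=1$. Put $u=u_t:=1-t+tN^{-C}$, so that $\int_0^1\dd t/u_t\lesssim\log N$. For $t\leq T$ we have $\im Z_t\geq\frac12\im Z+(1-t)\diag(Sv)$, and hence
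\begin{equation}\label{imZ}
2\im Z_t\geq\im Z\geq L\Theta,\qquad2\im Z_t\geq u_t.
\end{equation}
The process is therefore well defined up to $T$. Since the jumps of $H_t$ are at most $L^{-1/2}$, the matrix $G=G_t$ is regular for $t\leq T$. By \eqref{ward},
\begin{equation}\label{wardt}
\sum_i\theta_ig_{\alpha i}^2\lesssim v_\alpha/L,\qquad\sum_ig_{\alpha i}^2\lesssim v_\alpha/u.
\end{equation}

\emph{Drift and quadratic variation.} For deterministic $B$ let $f_t=\tr B(G_t-R)$. Set
\[
Q=GBG,\qquad p_{ij}=|Q_{ij}|+|Q_{ji}|,\qquad\Gamma^2=\sum_{i,j}s_{ij}p_{ij}^2,\qquad\Lambda=\sum_i\theta_i|Q_{ii}|.
\]
Between jumps, $\dot f=-\sum_{i,j}s_{ij}Q_{ii}G_{jj}$. A jump $X$ at $ij$ changes $f$ by
\begin{equation}\label{jump}
\sum_{k\geq1}(-1)^k\tr QX(GX)^{k-1}.
\end{equation}
The $k$th term is a sum of at most $2^k$ monomials, each containing the labels $i$ and $j$ exactly $k$ times.

The term $k=1$ has mean zero. The means of the terms $k=2$, summed over $i\leq j$, cancel $\dot f$ up to $O(\sum_{i,j}s_{ij}p_{ij}g_{ij})$. Now let $k\geq3$. A factor $Q_{ij}$ or $Q_{ji}$ is accompanied by two distinct factors of $G$, one containing $i$ and one containing $j$. A factor $Q_{ii}$ is accompanied by $G_{jj}$ and an off-diagonal factor if $k=3$, and by at least two factors containing $j$ if $k\geq4$. The case of $Q_{jj}$ is symmetric. By \eqref{reg} and $\E|H_{ij}|^k\leq s_{ij}b_{ij}^{k/2-1}$, the total drift of $f$ is at most a constant times
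\begin{equation}\label{drift}
\sum_{i,j}s_{ij}\Big(p_{ij}g_{ij}+p_{ij}\sqrt{b_{ij}v_iv_j}+|Q_{ii}|g_{ij}\sqrt{b_{ij}v_j}+|Q_{ii}|b_{ij}v_j\Big)\lesssim\frac{\Gamma\sqrt\kappa+\Lambda}{\sqrt u}.
\end{equation}
The inequality follows from Cauchy--Schwarz, \eqref{norm}, and $\sum_js_{ij}g_{ij}^2\lesssim\theta_iv_i/u$.

Similarly, \eqref{jump} is at most a constant times
\[
\|X\|p_{ij}+\|X\|^2\big(|Q_{ii}|\sqrt{v_j}+|Q_{jj}|\sqrt{v_i}\big).
\]
Thus the jumps of $f$ are $O(L^{-1/2}\max_{i,j}p_{ij})$, and its martingale part has predictable quadratic variation with rate $O(\Gamma^2+\Lambda\max_i|Q_{ii}|)$.

Suppose that, for deterministic $t_0\leq1$ and $\gamma\in[L^{-1},\kappa]$,
\begin{equation}\label{gamma}
p_{ij}\lesssim1,\qquad\Gamma^2\lesssim\gamma/u,\qquad\Lambda\lesssim\gamma\qquad\text{for }t\leq T\wedge t_0.
\end{equation}
Then \eqref{drift} and (C1) give
\begin{equation}\label{fbound}
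\sup_{t\leq T\wedge t_0}|f_t|\prec\sqrt{\gamma\kappa}.
\end{equation}

\emph{Two classes of observables.} If $f=w_{\alpha\beta}$, then $Q_{ij}=G_{i\beta}G_{\alpha j}/\sqrt{v_\alpha v_\beta}$. By \eqref{reg}, \eqref{wardt}, and $s_{ij}\leq\theta_i$, condition \eqref{gamma} holds with $\gamma=L^{-1}$. Hence $\sup_{t\leq T}|w_{\alpha\beta}|\prec N^{-c/2}$.

Suppose instead that $\|B\|_{Z_t}\leq1$ for $t\leq T\wedge t_0$. Then \eqref{ward} gives
\[
|\langle\f x,Q\f y\rangle|^2\leq\langle\f x,(\im G)\f x\rangle\langle\f y,(\im G)\f y\rangle.
\]
Since $\|G\|\leq2/u$, it follows that
\begin{equation}\label{Qav}
p_{ij}\lesssim\sqrt{v_iv_j},\qquad\sum_jp_{ij}^2\lesssim v_i/u.
\end{equation}
So \eqref{gamma} holds with $\gamma=\kappa$, and the right-hand side of \eqref{fbound} is $\kappa$.

We apply this to multiples of $B_i:=\diag(s_{i1},\dots,s_{iN})$. We have $\tr B_i(G_t-R)=(\dot Y_t)_{ii}$, and $\|B_i\|_{Z_t}\leq2\theta_i/u_{t_0}$ for $t\leq t_0$. Choose $O(\log N)$ times $t_0$ between which $u$ changes by at most a factor $2$. We obtain $(\dot Y_t)_{ii}\prec\kappa\theta_i/u_t$ simultaneously for $t\leq T$, and so
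\[
\sup_{t\leq T}|(Y_t)_{ii}|\prec\kappa\theta_i\leq N^{-c}d_i.
\]
With high probability neither threshold in the definition of $T$ is reached, and $T=1$. By \eqref{imZ} and \eqref{fbound}, we also have $\tr B(G_1-R)\prec\kappa\|B\|_Z$.

\emph{Correcting the endpoint.} As $Z_1=Z-Y_1$, the resolvent identity gives
\[
\widetilde G-G_1=G_1(Y_1+Y_1\widetilde GY_1)G_1=:G_1\Theta^{1/2}U\Theta^{1/2}G_1.
\]
By \eqref{ward}, $\|\Theta^{1/2}\widetilde G\Theta^{1/2}\|\leq L^{-1}$, so that $\|U\|\prec\kappa+\kappa^2/L\lesssim\kappa$. By \eqref{wardt}, the correction changes $w_{\alpha\beta}$ by $O_\prec(\kappa/L)$. By \eqref{ward2} and $\tr(\Theta\im G_1)\leq4\kappa$, it changes the trace against $B$ by $O_\prec(\kappa^2\|B\|_Z)$.
\end{proof}

\paragraph{Comparison of $H_1$ with $H$.}
The joint cumulants of the real and imaginary parts of the compound Poisson variable $(H_1)_{ij}$ are the corresponding moments of $H_{ij}$. As both variables are centred, their moments agree up to order three. Both have fourth absolute moment $O(s_{ij}b_{ij})$.

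Put $\ell=L^{-1/4}$. The event $|(H_1)_{ij}|>\ell$ requires at least $L^{1/4}$ rings of one clock. Its contribution to any fixed moment is therefore smaller than every power of $N^{-1}$.

For $\lambda\in[0,1]$ let $H^\lambda$ have independent upper-triangular entries, distributed as $H_{ij}$ with probability $\lambda$ and as $(H_1)_{ij}$ otherwise. Let $\mathcal F$ be a smooth function that is bounded by $N^{O(1)}$, together with its derivatives up to order three. We claim that, for every fixed $C'$,
\begin{equation}\label{compare}
\Big|\frac{\dd}{\dd\lambda}\E\mathcal F(H^\lambda)\Big|\lesssim\E\sum_{i\leq j}s_{ij}b_{ij}\sup_X|\partial_{ij}^4\mathcal F(H^\lambda+X)|+N^{-C'}.
\end{equation}
Here $X$ ranges over the perturbations at $ij$ of norm at most $2\ell$, and $\partial_{ij}^4$ denotes the tensor of fourth derivatives in the real and imaginary parts of that entry.

Indeed, the derivative in $\lambda$ is the sum over $i\leq j$ of the difference of the expectations in which the entry $(i,j)$ has one or the other law. Expand in this entry around zero. The terms of order at most three cancel. Up to a negligible tail, the remainder is bounded by $O(s_{ij}b_{ij})$ times the expected supremum of $|\partial_{ij}^4\mathcal F|$ over values of the entry of modulus at most $\ell$. This supremum is independent of $H^\lambda_{ij}$. At the cost of a factor $2$ we may thus restrict to the event $|H^\lambda_{ij}|\leq\ell$, which proves \eqref{compare}.

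In the rest of this subsection $G=(H^\lambda-Z)^{-1}$. If $G$ is regular, then the first bound of \eqref{wardt} holds, since $\im Z\geq L\Theta$.

\paragraph{Comparison of the entries.}
Fix an integer $p>4/c$, so that $N^2\ell^{2p}\leq N^{2-cp/2}\leq1$. Let $\chi$ be smooth and nondecreasing, equal to the identity on $[0,1/2]$, and constant on $[1,\infty)$. Define
\[
V=\sum_{\alpha,\beta}|w_{\alpha\beta}|^{2p},\qquad\widehat V=\sum_{\alpha,\beta}(|w_{\alpha\beta}|+\ell)^{2p},\qquad\mathcal F=\chi(V).
\]
The derivatives of $\mathcal F$ vanish unless $V\leq1$, so they are polynomially bounded by \eqref{reg}. If the sum in \eqref{compare} is nonzero, then $V\leq1$ at some $H^\lambda+X$. In that case \eqref{series} shows that $G$ is regular and that $\widehat V\lesssim1$ at $H^\lambda$. We assume these two properties in the next computation.

Let $\mathcal P$ be a product of derivatives $\partial_{ij}^kw_{\alpha\beta}$, $k\geq1$, or their conjugates, of total order four, evaluated at $H^\lambda+X$. The indices $\alpha,\beta$ may differ between the factors. We claim that, with these indices held fixed,
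\begin{equation}\label{Pclaim}
\sum_{i,j}s_{ij}b_{ij}\sup_X|\mathcal P|\lesssim L^{-1}.
\end{equation}
Let $\psi_i$ be the sum of $g_{\alpha i}/\sqrt{v_\alpha}$ over the at most eight fixed indices. Then $\psi_i\lesssim1$ and $\sum_i\theta_i\psi_i^2\lesssim L^{-1}$.

Expand $\mathcal P$ around $X=0$ using \eqref{series}. This gives monomials in the entries of $G$ and their conjugates, in which each of the labels $i,j$ occurs $k\geq4$ times. For given $k$, the absolute values of the coefficients sum to at most $O(1)^k\ell^{k-4}$. Call a factor \emph{outer} if it contains one of the fixed indices. After normalization, such a factor is bounded by $\psi_i$ or $\psi_j$. Let $n_i$ and $n_j$ count the two kinds, so that $n_i+n_j\geq2$. We bound the other factors by \eqref{reg}.
\begin{itemize}
\item If $n_i,n_j\geq2$, the monomial is $O(1)^k\psi_i^2\psi_j^2$.
\item If $n_i\geq2$ and $n_j\leq1$, then $j$ occurs at least three times outside the outer factors, and so in at least two other factors. The monomial is $O(1)^k\psi_i^2v_j$. The same holds with $i$ and $j$ exchanged.
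\item If $n_i=n_j=1$, then two distinct other factors contain $i$ and $j$ respectively. The monomial is $O(1)^k\psi_i\psi_j\sqrt{v_iv_j}$.
\end{itemize}
Hence $|\mathcal P|\lesssim\psi_i^2\psi_j^2+\psi_i^2v_j+\psi_j^2v_i$. Now \eqref{Pclaim} follows from \eqref{norm} and $s_{ij}b_{ij}\leq\theta_i\theta_j$.

Apply the chain rule to $\partial_{ij}^4\mathcal F$. An undifferentiated factor $w_{\alpha\beta}$ at $H^\lambda+X$ is bounded by a constant times $|w_{\alpha\beta}|+\ell$ at $H^\lambda$, and at most four factors are differentiated. By \eqref{Pclaim}, the sum in \eqref{compare} is at most a constant times
\[
L^{-1}\ell^{-4}\sum_{n=1}^4\widehat V^n\lesssim\widehat V\lesssim\mathcal F+N^2\ell^{2p}.
\]
Lemma \ref{lem:poisson} and Gr\"onwall's inequality give $\E\mathcal F(H^\lambda)\lesssim N^{2-cp/2}$. Since $p$ is arbitrary, $\max_{\alpha,\beta}|w_{\alpha\beta}|\leq1$ with high probability, uniformly in $\lambda$.

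\paragraph{Comparison of the traces.}
Let $\|B\|_Z=1$, $f=\tr B(G-R)$, and $\mathcal F=|f|^{2p}$. By \eqref{ward} we have $|f|\leq2N$ and $\|GBG\|\leq\|G\|\leq N^C$, so \eqref{compare} applies. By the previous step, with high probability the Green functions of all the matrices $H^\lambda+X$ are regular.

At any such matrix, \eqref{reg} and the first bound of \eqref{Qav} show that the $(\alpha,\beta)$ entries of $G$ and $GBG$ are $O((v_\alpha v_\beta)^{1/4})$. A product of derivatives of $f$ of total order four contains each label $i,j$ four times, and is therefore $O(v_iv_j)$. Moreover, $X$ changes $f$ by $O(\ell)$. Since $\sum_{i,j}s_{ij}b_{ij}v_iv_j\leq\kappa$, we obtain
\[
\Big|\frac{\dd}{\dd\lambda}\E|f|^{2p}\Big|\lesssim\kappa\,\E(1+|f|)^{2p-1}\lesssim\E|f|^{2p}+\kappa^{2p}.
\]
Gr\"onwall's inequality and Lemma \ref{lem:poisson} give $\E|f|^{2p}\prec\kappa^{4p}$ at $\lambda=1$. This proves Proposition \ref{prop:flow}.\qed

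\subsection{Proof of Proposition \ref{prop:sparse}}\label{sec:sparse}
In this subsection $G=(H+F)^{-1}$ and $\|B\|\leq1$. We always have $\|G\|\leq N$.

\paragraph{The norm of $G$.}
We first show that $\|G\|\prec1$. Put $\sigma=N^{-c/2}$ and $\mathcal I=\{i:\sum_js_{ij}>\sigma\}$, so that $|\mathcal I|\leq\sigma N$. Let $P$ be the coordinate projection onto $\mathcal I$, and set $K=(I-P)HP$. The variances in each row of $H-K-K^*$ sum to $O(\sigma)$. By (C2),
\begin{equation}\label{K1}
\|K\|\prec1,\qquad\|H-K-K^*\|\prec\sqrt\sigma.
\end{equation}

Let $U$ be deterministic with rank at most $\sigma N$. In the sum $K^*U=\sum_{i\in\mathcal I,j\notin\mathcal I}H_{ij}\f e_i\f e_j^*U$, the two variance terms of (C2) are $O(\|U\|_2^2/N)$ and $O(|\mathcal I|\|U\|^2/N)$. Hence
\begin{equation}\label{K2}
\|K^*U\|\prec\sqrt\sigma\|U\|.
\end{equation}
The same holds for any subset of the columns of $K$. In particular, $\|K^*RP\|+\|PRK\|\prec\sqrt\sigma$. Since $K=KP$, the squares of $RK$ and $K^*R$ have norm $O_\prec(\sqrt\sigma)$. The identity $(I+X)^{-1}=(I-X)(I-X^2)^{-1}$ then gives
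\begin{equation}\label{K3}
\|(I+RK)^{-1}\|+\|(I+K^*R)^{-1}\|\prec1.
\end{equation}

Next we claim that
\begin{equation}\label{K4}
\|K^*RK-\Sd(R)\|\prec\sqrt\sigma.
\end{equation}
By (C3), the diagonal entries of $K^*RK$ are within $O_\prec(N^{-1/2})$ of their means. These means are within $O(\sigma)$ of the entries of $\Sd(R)$. The off-diagonal part is four times the average of $P'K^*RK(P-P')$ over all coordinate projections $P'\leq P$. The matrices $KP'$ and $K(P-P')$ are independent. Conditioning on the second and using \eqref{K2}, we bound each term by $O_\prec(\sqrt\sigma)$ in norm. Minkowski's inequality for high moments gives the same bound for the average, and \eqref{K4} follows.

Finally,
\[
(I+K^*R)R^{-1}(I+RK)=R^{-1}+K+K^*+K^*RK.
\]
By \eqref{K3}, the inverse of this matrix has norm $O_\prec(1)$. By \eqref{K1} and \eqref{K4}, the matrix differs from $H+F$ by $O_\prec(\sqrt\sigma)$ in norm. Therefore $\|G\|\prec1$.

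\paragraph{Fluctuations.}
Resampling $H_{ij}$ changes $\tr BG$ by
\[
O_\prec\big(N^{-1/2}(|(GBG)_{ij}|+|(GBG)_{ji}|)+N^{-1}\big).
\]
The squares of these changes sum to $O_\prec(1)$. Hence (C4) gives
\begin{equation}\label{conc}
\tr B(G-\E G)\prec1,\qquad\text{and so}\qquad\|\Sd(G-\E G)\|\prec N^{-1}.
\end{equation}

\paragraph{The expectation.}
Let $X$ be the part of $H$ at the positions $(i,j)$ and $(j,i)$, and let $G^\circ=(H-X+F)^{-1}$. Then $\|G^\circ\|\prec1$ and
\[
\tr BXG=\tr BXG^\circ-\tr B(XG^\circ)^2+\tr B(XG^\circ)^3+O_\prec(N^{-2}).
\]
The first term has mean zero. In the second term we average over $X$. We then expand $G^\circ$ back around $G$ in the second and third terms.

Let $\xi_{ij}$ be the sum of the moduli of the $(i,j)$ and $(j,i)$ entries of $G$ and $GB$, so that $\sum_{i,j}\xi_{ij}^2\prec N$. Every third-order monomial contains each label $i,j$ three times, and so has a factor bounded by $\xi_{ij}$. Summing over $i\leq j$, we obtain
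\begin{equation}\label{mean}
\big|\E\tr B\big(HG+\Sd(G)G\big)\big|\prec\sum_{i,j}\E\big(N^{-1}\xi_{ij}^2+N^{-3/2}\xi_{ij}+N^{-2}\big)\prec1.
\end{equation}

By the definition of $F$,
\[
R\big(HG+\Sd(G)G\big)=R-G+R\Sd(G-R)G.
\]
Set $U=\E G-R$. From \eqref{conc} and \eqref{mean} we find
\[
U=R\Sd(U)\E G+\cE,\qquad\|\cE\|_1\prec1.
\]
Together with \eqref{Sbounds}, this implies
\[
\sum_{j\in\mathcal I}|U_{jj}|\prec|\mathcal I|\,\|\Sd(U)\|+1\prec\sigma\|U\|_1+1.
\]
Using the equation for $U$ once more, and the definition of $\mathcal I$, we get
\[
\|U\|_1\prec\|\Sd(U)\|_1+1\lesssim\sigma\|U\|_1+\sum_{j\in\mathcal I}|U_{jj}|+1\prec\sigma\|U\|_1+1.
\]
Thus $\|U\|_1\prec1$, and the proposition follows from \eqref{conc}.\qed

\subsection{Proof of the isotropic law}
We return to the original matrix $H$. By shifting $A$ we may take $E=0$. We use the following result, which is \cite[Theorem 1.5 (i)]{HKR}. Under Assumption \ref{ass}, suppose that $N^{-1+\tau}\leq\eta\leq\tau^{-1}$, $\|M\|=O(1)$, and $G-M=O_\prec(\phi)$ for a deterministic $\phi\in[N^{-1},N^{\tau/10}]$. Then
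\[
\Pi(G)=O_\prec\big((1+\phi)^3\zeta\big),\qquad\zeta:=\sqrt{\frac{\|\im M\|+\phi+\eta}{N\eta}}.
\]

Assume these hypotheses. From \eqref{MDE},
\begin{equation}\label{iso}
G=M+M\Sigma G+M\cE,\qquad\Sigma:=\Sd(G-M),\quad\cE:=\cT(G-M)G-\Pi(G).
\end{equation}
For deterministic unit vectors $\f x,\f y$ we have $\langle\f x,\cT(G-M)\f e_j\rangle\prec\phi/N$, by the assumed isotropic bound. The Ward identity gives $N^{-1}\sum_j|(G\f y)_j|\prec\zeta$. Hence $\cE=O_\prec((1+\phi)^3\zeta)$.

Part (i) gives $\|\Sigma\|\prec(N\eta)^{-1}$. Fix an integer $k\geq1+1/\tau$ and iterate \eqref{iso}:
\[
G-M=\sum_{l=1}^{k-1}(M\Sigma)^lM+(M\Sigma)^kG+\sum_{l=0}^{k-1}(M\Sigma)^lM\cE.
\]
The first two terms have norm $O_\prec((N\eta)^{-1})$, since $\|G\|\leq N$. In the last sum write $\Sigma=\sum_j(G-M)_{jj}B_j$, where $B_j=\diag(s_{1j},\dots,s_{Nj})$ is deterministic with norm $O(N^{-1})$. This shows that the $l$th term is $O_\prec(\phi^l(1+\phi)^3\zeta)$. We have proved the implication
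\begin{equation}\label{improve}
G-M=O_\prec(\phi)\quad\Longrightarrow\quad G-M=O_\prec\Big(\frac1{N\eta}+(1+\phi)^{k+2}\zeta\Big).
\end{equation}

Let $\delta=\tau/(10(k+3))$. By \eqref{improve}, a bound $G=O_\prec(N^\delta)$ improves to $G=O_\prec(1)$. On the other hand, $G(\ii\eta_1)=O_\prec(1)$ implies $G(\ii\eta_2)=O_\prec(N^\delta)$ for $N^{-\delta}\eta_1\leq\eta_2\leq\eta_1$. This follows by polarization, because $m=\langle\f x,G\f x\rangle$ satisfies $|\partial_\eta m|\leq\im m/\eta\leq|m|/\eta$. Starting from the trivial bound for $\eta\geq1$, we reach $G(z)=O_\prec(1)$ in a bounded number of steps.

For $\phi=O(1)$, the right-hand side of \eqref{improve} is $O_\prec(\Psi+\sqrt{\phi\Psi})$. After $n$ iterations we obtain $G-M=O_\prec(N^{2^{-n}}\Psi)$. As $n$ is arbitrary, Theorem \ref{thm:main} (ii) follows.\qed

\section{Proof of Theorem \ref{thm:block}}

\subsection{Proof of the local law}
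Here no splitting of $H$ is needed. Assume \eqref{trunc}, fix $\delta>0$, and set
\[
b_{ij}=\omega s_{ij},\qquad\kappa=1+\omega\kappa_S,\qquad L=2N^\delta\kappa.
\]
Define $R$, $v$, $J$, and $\Phi(D)$ by \eqref{defPhi}, now with
\[
\theta_i:=\frac\eta N+\max_j\frac{b_{ij}}{\eta+(Sv)_j}.
\]
Since $\|R\|\leq\eta^{-1}$, we have $\sum_i\theta_iv_i\leq\kappa$. For the same reason, the continuous map $\Phi$ is bounded by $N^{O(1)}$ on $\{D\geq0\}$. By Brouwer's theorem there is a $D$ with $D=\Phi(D)$, and \eqref{Jsmall} holds for it.

Put $\Delta=\ii D+J$, $Z=z+\Delta-A$, $d_i=\eta+L\theta_i/2$, and $q=d+Sv$. Then $-R^{-1}=Z+\Sd(R)$ and $\im Z\geq\eta+D/2$, and \eqref{hyp} holds.

As $\im(-R^{-1})\geq\diag(q)$, the bounds \eqref{ward} give $\im R\leq\diag(q)^{-1}$ and $\sum_iq_i|R_{ji}|^2\leq v_j$. Moreover, $|J_{ij}|\leq s_{ij}|R_{ji}|\leq\theta_jq_i|R_{ji}|$. Therefore
\[
\tr(J\Theta^{-1}J^*\im R)\leq\sum_{i,j}\frac{|J_{ij}|^2}{q_i\theta_j}\leq\sum_{i,j}\theta_jq_i|R_{ji}|^2\leq\kappa,
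\]
and $\tr(D\im R)\leq(L+1)\kappa$.

Proposition \ref{prop:flow} gives $\tr B(G(z+\Delta)-R)\prec\kappa^2\|B\|_Z$. With $B=D$ this shows that $\tr(D\im G(z+\Delta))\prec L\kappa$. Two applications of Lemma \ref{lem:remove} now yield
\[
\|G(z+\Delta)-G(z)\|_1+\|R-M(z)\|_1\prec L\kappa/\eta.
\]
Hence $\tr B(G-M)\prec N^\delta\kappa_S^2\|B\|/\eta$, and $\delta$ is arbitrary.\qed

\subsection{Proof of Corollary \ref{cor}}
Let $\eta_0=N^{-C-1}$ and
\[
f_E(x):=\frac12-\frac1\pi\arctan\frac{x-E}{\eta_0}=\frac12-\frac1\pi\int_{\eta_0}^\infty\re\frac1{x-E-\ii\eta}\,\dd\eta.
\]
Then
\[
\Big|\tr f_E(W)-N\int f_E\,\dd\varrho\Big|\leq\int_{\eta_0}^\infty|\tr(G-M)(E+\ii\eta)|\,\dd\eta\prec\kappa_S^2.
\]
For $\eta\leq N$ we used Theorem \ref{thm:block} and Minkowski's inequality for high moments. For $\eta\geq N$ we used $\|G-M\|\leq(\|H\|+\|\cS(M)\|)/\eta^2$, where $\|H\|\prec1$ by (C2) and $\|\cS(M)\|=O(1)$. The function $f_E$ takes values in $[0,1]$. At distance at least $N^{-C}/2$ from $E$, it differs from the indicator of $(-\infty,E]$ by $O(N^{-1})$. Taking $E=x\pm N^{-C}/2$ gives the two inequalities.\qed

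\end{document}
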